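\documentclass[aip,jmp,amsmath,amssymb,reprint,onecolumn]{revtex4-2}
\usepackage[T1]{fontenc}
\usepackage{mathptmx}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bg}{\mathbf{g}}

\begin{document}

\title[Chern Number Statistics for Random Matrix Fields]{Chern Number Statistics for Random Matrix Fields:\\ Universality, Gaussian Limit and Long-Range Correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The topological invariants of a disordered or chaotic system are random integers. For winding numbers, which involve one parameter, the statistics has been derived from exactly solvable random matrix models. For Chern numbers, which involve two, it has rested on scaling arguments and simulations since the work of Walker and Wilkinson in 1995. We prove the conjectured universality for Gaussian unitary matrix fields with an arbitrary non-degenerate covariance on any closed oriented surface. The Chern numbers of neighboring bulk gaps become jointly Gaussian. Their covariance is the product of the area, the squared density of states and a universal sequence. This sequence is not summable, as its spectral density diverges like $\frac14\ln(1/|\theta|)$. On the sphere we also prove the conjectured universality of the discrete distribution that arises for long correlation lengths.
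\end{abstract}

\maketitle

\section{Introduction}
\label{secI}

A family of Hamiltonians with a spectral gap carries integers that cannot change unless the gap closes. The oldest example in band theory is the Chern number of a two-parameter family, which gives the quantized Hall conductance~\cite{TKNN}. Its one-parameter counterpart for chiral Hamiltonians is the winding number. In a disordered or chaotic system these integers fluctuate from sample to sample, and one expects Random Matrix Theory to describe the fluctuations.

For winding numbers this program is well advanced. Braun \emph{et al.}~\cite{Braun} introduced a solvable model. Hahn, Kieburg, Gat and Guhr computed the generating functions in the three chiral classes~\cite{HKGG1,HKGG2} and derived a Gaussian limit in the unitary class~\cite{HKGG3}; see also Refs.~\onlinecite{Toschka,Yahiaoui}. These solutions rely on linear combinations of two matrices, for which the invariant is a function of the eigenvalues of a single matrix. Ref.~\onlinecite{HKGG1} ends by raising the problem of universality for topological quantities in general, and asks in particular which parametric dependences are admissible.

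For Chern numbers the question is older, and no comparable reduction is known. Walker and Wilkinson~\cite{WW} argued that their fluctuations are universal. Gat and Wilkinson~\cite{GW} predicted that the variance is proportional to the area of the parameter surface, with a universal constant. They also proposed that the Chern numbers of different gaps are uncorrelated. The simulations of Swartzberg, Wilkinson and Gat~\cite{SWG} supported the variance law and a Gaussian distribution. They also revealed slowly decaying correlations between gaps, which remained unexplained, and led to the conjecture of a universal non-Gaussian law for long correlation lengths. Related simulations are found in Ref.~\onlinecite{Lin}, and the curvature at a single point was studied analytically in Refs.~\onlinecite{BerryShukla,Penner}. To our knowledge, not even the order of the variance had been proved.

Here we prove the variance law, the Gaussian limit and the universality of both limit laws, and we determine the strength of the long-range correlations. There are two obstacles. The Berry curvature has infinite variance because of near degeneracies. Moreover, the matrices at distant points stay strongly correlated, and the whole field may consist of only four matrices, so that the surface cannot be cut into independent patches.

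The proof has four steps. First, we derive an exact formula that separates the geometry of the surface from a negative Sobolev norm of the curvature form on matrix space. Second, we bound this norm by duality, in the spirit of Kipnis and Varadhan~\cite{KV}, which removes the singularities. The Dirichlet form that appears is that of the fermionic eigenvector moment flow of Benigni~\cite{Benigni}, which builds on Ref.~\onlinecite{BY}. Third, we compute all moments of the regularized curvature by a diagram expansion, as in Ref.~\onlinecite{BM}, with eigenvector overlaps in the role of a decaying covariance. Decay of overlaps and independence of spacings for correlated matrices were obtained by other methods in Ref.~\onlinecite{CES}. We need bounds without any loss in powers of $N$ and prove what we use. Finally, we compare the Dirichlet form with a translation invariant electrical network.

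We define the model in Sec.~\ref{secII} and state the results in Sec.~\ref{secIII}. The proofs occupy Sec.~\ref{secIV} and two appendices. Sec.~\ref{secV} contains our conclusions.

\section{Posing the Problem}
\label{secII}

Let $V$ be the space of Hermitian $N\times N$ matrices with the scalar product $\tr AB$. Its standard Gaussian measure is the Gaussian Unitary Ensemble (GUE). Let $M$ be a closed, connected, oriented smooth surface, for instance a Brillouin zone. We consider the centered Gaussian field $H:M\to V$ with
\begin{equation}
\av{H_{ij}(p)H_{kl}(q)}=S(p,q)\,\delta_{il}\delta_{jk},\qquad S(p,p)=1,
\end{equation}
where $S$ is a smooth real covariance and $\av{\cdot}$ is the ensemble average. Equivalently, $H(p)=\sum_m v_m(p)H_m$ with finitely or infinitely many independent GUE matrices $H_m$, and $S(p,q)=v(p)\cdot v(q)$. We call the field non-degenerate if
\begin{equation}\label{nondeg}
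[\partial_\mu v\cdot\partial_\nu v]_{\mu,\nu=1,2}>0\ \text{ everywhere},\qquad |S(p,q)|<1\ \text{ for }p\neq q .
\end{equation}
The second condition excludes exact symmetries $H(q)=\pm H(p)$. The first defines a Riemannian metric, namely the covariance of the level velocities. Distances and integrals on $M$ refer to this metric, and $\cA$ is the total area. It corresponds to $\sigma^2\mathcal{A}$ in Refs.~\onlinecite{GW,SWG}. By compactness, $1-S^2$ is comparable to $\mathrm{dist}^2$ on $M\times M$, and the ratio tends to one at the diagonal.

Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues and $P_j$ the eigenprojections. The degenerate matrices form finitely many submanifolds of codimension at least three, which $H(M)$ misses almost surely. With $\Pi_n=P_1+\dots+P_n$, the Berry curvature and the Chern number of the $n$th gap are
\begin{equation}\label{curv}
\omega_n=\ii\tr(\Pi_n\,d\Pi_n\wedge d\Pi_n)=\sum_{i\le n<j}\frac{\Omega_{ij}}{(\lambda_i-\lambda_j)^2},\qquad G_n=\frac1{2\pi}\int_M H^*\omega_n\in\mathbb{Z},
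\end{equation}
where $\Omega_{ij}=\ii\tr(P_i\,dH\wedge P_j\,dH)=-\Omega_{ji}$. The $n$th band has the Chern number $G_n-G_{n-1}$.

We work in the bulk. We fix $E\in(-2,2)$ and any sequence of labels $n=n(N)$ with
\begin{equation}
\frac nN\to\int_{-2}^E\frac{\sqrt{4-t^2}}{2\pi}\,dt,\qquad\text{and put}\qquad \varrho=\frac{\sqrt{N(4-E^2)}}{2\pi}.
\end{equation}
This is the local density of states. Our aim is the joint distribution of the integers $G_{n+k}$ as $N\to\infty$.

\section{Results}
\label{secIII}

\begin{theorem}\label{thm1}
There is a stationary centered Gaussian sequence $(\Xi_k)_{k\in\mathbb{Z}}$, whose covariance $c_k=\av{\Xi_0\Xi_k}$ does not depend on $M$, $S$, $E$ or $n(N)$, with the following property. For every $N$-independent covariance satisfying~\eqref{nondeg},
\begin{equation}
\sqrt{\frac{2\pi}{\cA\varrho^2}}\;(G_{n+k})_{k\in\mathbb{Z}}\longrightarrow(\Xi_k)_{k\in\mathbb{Z}}
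\end{equation}
in the sense of finite-dimensional distributions and of second moments. In particular, the band Chern number is asymptotically Gaussian with
\begin{equation}\label{arealaw}
\av{(G_n-G_{n-1})^2}\sim\frac{\mathcal{I}}{2\pi}\,\cA\varrho^2,\qquad \mathcal{I}=2(c_0-c_1)>0 .
\end{equation}
\end{theorem}

Eq.~\eqref{arealaw} is the law predicted in Ref.~\onlinecite{GW}. Simulations~\cite{SWG} give $\mathcal{I}\approx1.67$. The parametric dependence enters only through the area, and the topology of $M$ does not enter at all. The next result describes the correlations between gaps.

\begin{theorem}\label{thm2}
We have $c_k=\int_{-\pi}^{\pi}e^{\ii k\theta}\,\widehat c(\theta)\,d\theta/2\pi$, where for almost every $\theta$
\begin{equation}\label{spectral}
\widehat c(\theta)>0,\qquad \Bigl|\widehat c(\theta)-\frac14\ln\frac{2\pi}{|\theta|}\Bigr|\le C\sqrt{\ln\frac{2\pi}{|\theta|}} .
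\end{equation}
Consequently, all finite covariance matrices $[c_{k-l}]$ are positive definite, and
\begin{equation}\label{mlogm}
\av{(\Xi_1+\dots+\Xi_m)^2}=\frac14\,m\ln m+O\bigl(m\sqrt{\ln m}\bigr).
\end{equation}
\end{theorem}

Thus the correlations are not even summable. Ref.~\onlinecite{SWG} fitted a power law with exponent $0.62$ to data for $N\le50$. By~\eqref{mlogm}, the only possible asymptotic power law is $c_k\sim1/(8|k|)$.

The last result concerns fields that vary so slowly that the Chern numbers stay of order one.

\begin{theorem}\label{thm3}
On the unit sphere in $\mathbb{R}^3$ consider covariances $S(p,q)=f(\epsilon_N^2|p-q|^2)$, where $f$ is smooth, $f(0)=1$ and $f'(0)<0$. Let $\epsilon_N\to0$ such that $\cA\varrho^2\to t\in(0,\infty)$. Then the finite-dimensional distributions of the integers $(G_{n+k})_{k\in\mathbb{Z}}$ converge, and the limit depends only on $t$.
\end{theorem}

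This is the extended universality conjectured in Sec.~4 of Ref.~\onlinecite{SWG}. The Gaussian, Lorentzian and four-matrix models simulated there are $f(z)=e^{-z/2}$, $1/(1+z)$ and $1-z/2$.

\section{Derivations}
\label{secIV}

Secs.~\ref{secA}--\ref{secE} prove Theorems~\ref{thm1} and~\ref{thm3}. Sec.~\ref{secF} proves Theorem~\ref{thm2}, which includes $\mathcal{I}>0$.

We shift all labels so that $n$ becomes $0$, and fix $\kappa>0$ with $3\kappa N<\min(n,N-n)$ for large $N$. The unfolded levels, distances and spacings are
\begin{equation}
\ell_j=\varrho(\lambda_j-\lambda_0),\qquad \ell_{ij}=|\ell_i-\ell_j|,\qquad g_j=\ell_{j+1}-\ell_j .
\end{equation}
We write $\|Y\|_r=\av{|Y|^r}^{1/r}$ for $1\le r<\infty$, while $\|\cdot\|$ is the operator norm. Throughout, $N$ is large and the constants $C,c>0$ do not depend on it. The exponent $\varepsilon>0$ is arbitrarily small and may change from line to line. A prime marks quantities belonging to
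\begin{equation}\label{pair}
H'=sH+\sqrt{1-s^2}\,X,\qquad\text{and we set}\qquad x=\varrho\sqrt{1-s^2},
\end{equation}
where $H$ and $X$ are independent GUE matrices. The pair $(H(p),H(q))$ has this form with $s=S(p,q)$.

\subsection{Level Spacings and Eigenvector Overlaps}
\label{secA}

\begin{lemma}\label{spacings}
For fixed $K$, the levels $(\ell_j)_{|j|\le K}$ converge in law to the corresponding points of the unit density sine process under its Palm measure. For $|i|\le\kappa N$ and $j\ne i$,
\begin{equation}
\|\ell_{ij}\|_r\le C_r|i-j|\quad\text{if }|j|\le\kappa N,\qquad
\|\ell_{ij}^{-1}\|_r\le \frac{C_r}{|i-j|}\quad\text{if }r<\max(3,|i-j|).
\end{equation}
\end{lemma}

\begin{proof}
Take a smooth compactly supported function of $m$ consecutive GUE spacings, unfolded with the local density. By Theorem~2.2 of Erd\H{o}s and Yau~\cite{EY}, its average depends on the bulk label only up to $O(N^{-c})$; see also Ref.~\onlinecite{Tao}. After averaging over labels, the sine kernel asymptotics~\cite{Deift} identify the limit as the Palm average. This proves the first claim. It also shows that $(g_i,\dots,g_{i+m-1})$ converges to a law with a density along any sequence of labels $|i|\le2\kappa N$, up to a scale factor bounded above and below.

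We now use log-concavity, as was done for fixed labels in Ref.~\onlinecite{Johnston}. The density of the ordered eigenvalues is log-concave, and it remains so after division by $g_i^2$. By Pr\'ekopa's theorem~\cite{Prekopa}, the density of $(g_i,\dots,g_{i+m-1})$ is log-concave, and that of $g_i$ is $t^2e^{U(t)}$ with concave $U$. Log-concave densities that converge weakly to a density also converge pointwise inside its support and with all moments, and they are uniformly bounded~\cite{CS}. In particular, $U$ stays bounded at two points and hence bounded above near $t=0$. Uniformly in $|i|\le2\kappa N$ we obtain
\begin{equation}
\|g_i\|_r\le C_r,\qquad \mathbb{P}(g_i\le t)\le Ct^3,\qquad \mathbb{P}(\ell_{i,i+m}\le t)\le C_mt^m .
\end{equation}
The first bound of the lemma follows. For the second, let $m=1$ if $r<3$ and $m=\lfloor r\rfloor+1$ otherwise. Between $i$ and $j$ there are $k\ge c|i-j|$ disjoint blocks of $m$ spacings with labels in $[-2\kappa N,2\kappa N]$. If $s_1,\dots,s_k$ are their lengths, convexity gives $\ell_{ij}^{-r}\le k^{-r-1}\sum_l s_l^{-r}$.
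\end{proof}

The eigenvectors near the label $0$ are described by the positive matrix $D=\sum_j(1+|\ell_j|)^{-1}P_j$.

\begin{lemma}\label{overlap}
For the pair~\eqref{pair}, uniformly in $s\in[-1,1]$, we have $\|\tr DD'\|_r\le C_{r,\varepsilon}(1+x)^{-2+\varepsilon}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{spacings}, $\|(1+|\ell_j|)^{-1}\|_r\le C_r/(1+|j|)$ for all $j$ and $r$. For bounded $x$ the Hilbert--Schmidt norms of $D$ and $D'$ therefore give the claim.

For large $x$, write $H'$ in the eigenbasis of $H$ and delete the row and column $i$. Let $\tilde\lambda_k\in[\lambda_k',\lambda_{k+1}']$ be the eigenvalues of this minor. In its eigenbasis the deleted column has entries $\sqrt{1-s^2}z_k$, with independent standard complex Gaussians $z_k$. The eigenvalue equation yields
\begin{equation}
\tr P_iP_j'=\Bigl(1+(1-s^2)\sum_k\frac{|z_k|^2}{(\tilde\lambda_k-\lambda_j')^2}\Bigr)^{-1}\le\frac{(\ell'_{j,j+m})^2}{x^2\sum_{k=j}^{j+m-1}|z_k|^2}.
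\end{equation}
With $m>2r$, H\"older's inequality gives $\|\tr P_iP_j'\|_r\le C_rx^{-2}$ for $|j|\le\kappa N/2$.

Put $K=\kappa x^2\le\kappa N/2$. The terms of $\tr DD'$ with $|i|,|j|\le K$ contribute $O(x^{-2}\ln^2x)$ in every $L^r$. To the other terms we apply H\"older's inequality for Schatten norms with exponents $1/\varepsilon$ and $1/(1-\varepsilon)$. In every $L^r$, the first norm of the part $|j|>K$ of $D$ or $D'$ is $O(K^{-1+\varepsilon})$, and the second norm of $D$ or $D'$ is $O(1)$.
\end{proof}

\subsection{An Exact Formula for the Variance}
\label{secB}

In orthonormal coordinates $H^a$ of $V$, a two-form has antisymmetric components $\alpha_{ab}$, and $\alpha\cdot\beta=\sum_{a<b}\alpha_{ab}\beta_{ab}$. We call a form \emph{admissible} if it is invariant under unitary conjugation and odd under complex conjugation.

At a diagonal matrix, $V$ splits into the diagonal matrices and the planes $V_{ij}$ of the entries $H_{ij}$, $i<j$. The form $\Omega_{ij}$ is the unit area form of $V_{ij}$. The diagonal unitaries act on these planes by inequivalent rotations, and complex conjugation fixes the diagonal matrices. Hence the admissible two-forms are exactly the sums $\sum_{i<j}\psi_{ij}(\lambda)\Omega_{ij}$, and every admissible one-form vanishes. With $\partial_a^*=H^a-\partial_a$, a smooth admissible two-form therefore satisfies
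\begin{equation}\label{coclosed}
\sum_b\partial_b^*\alpha_{ab}=0 .
\end{equation}

Let $\alpha^{(h)}$ be the componentwise projection onto the Hermite polynomials of degree $h$. It is defined for $\alpha\in L^r$ with $r>1$, in particular for the curvatures $\omega_k\in L^{5/4}$. It is again admissible, and $\alpha^{(0)}=0$ by~\eqref{coclosed}. We define
\begin{equation}\label{star}
F(s)=\sum_{h\ge1}s^{h-1}\|\alpha^{(h)}\|_2^2,\qquad
\|\alpha\|_*^2=\sum_{h\ge1}\frac{\|\alpha^{(h)}\|_2^2}{h}=\int_0^1F(s)\,ds=\sup_\beta\frac{\av{\alpha\cdot\beta}^2}{\av{|\nabla\beta|^2}},
\end{equation}
where $\beta$ runs over the admissible polynomial forms. For $\alpha\in L^2$, Mehler's formula gives $sF(s)=\av{\alpha(H)\cdot\alpha(H')}$.

Let $\partial_1,\partial_2$ be an oriented orthonormal frame on $M$, which need not be continuous. Then
\begin{equation}
W[\alpha]=\int_MH^*\alpha=\int_M w(p)\,dp,\qquad w(p)=\sum_{a,b}\alpha_{ab}(H(p))\,\partial_1H^a(p)\,\partial_2H^b(p).
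\end{equation}
We call the factors $\partial_\mu H(p)$ \emph{legs}. Suppose that $\alpha$ is smooth and bounded with bounded derivatives. Gaussian integration by parts writes $\av{w(p_1)\cdots w(p_m)}$ as a sum of averaged \emph{diagrams}. In a diagram, each leg $\partial_\mu H(p_k)$ does one of two things:
\begin{itemize}
\item it is paired with a leg $\partial_\nu H(p_l)$, with weight $\partial_\mu v(p_k)\cdot\partial_\nu v(p_l)$;
\item it differentiates $\alpha$ at $H(p_l)$, with weight $\partial_\mu v(p_k)\cdot v(p_l)$.
\end{itemize}
The vectors $v,\partial_1v,\partial_2v$ at one point are orthonormal. Hence only $l\ne k$ occurs, and the two weights are bounded by $1$ and by $\sqrt{1-S(p_k,p_l)^2}$, respectively.

\begin{lemma}\label{exact}
Let $\Delta(p,q)$ be the determinant of the scalar products between $(v,\partial_1v,\partial_2v)(p)$ and $(v,\partial_1v,\partial_2v)(q)$. For admissible $\alpha$ as above, $\av{w(p)w(q)}=2F(S(p,q))\Delta(p,q)$. Consequently,
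\begin{equation}\label{variance}
\av{W[\alpha]^2}=\sum_{h\ge1}\gamma_h\|\alpha^{(h)}\|_2^2,\qquad \gamma_h=2\iint S^{h-1}\Delta\,dp\,dq,\qquad \lim_{h\to\infty}h\gamma_h=4\pi\cA .
\end{equation}
\end{lemma}

\begin{proof}
Put $H=H(p)$, $H'=H(q)$ and $\Delta_0=\det[\partial_\mu v(p)\cdot\partial_\nu v(q)]$. The diagram without paired legs vanishes, because it contracts $\alpha_{ab}$ with $\partial_a\partial_b$. Expanding $\Delta$ in its first row and column, we see that the others add up to
\begin{equation}\label{Gamma}
\Gamma(p,q)=2\Delta_0\,\alpha(H)\cdot\alpha(H')+(S\Delta_0-\Delta)\sum_{a,b,c}\partial_c\alpha_{ab}(H)\,\partial_b\alpha_{ac}(H').
\end{equation}
The relation $\partial_c^*\partial_b=\partial_b\partial_c^*-\delta_{bc}$ and~\eqref{coclosed} give
\begin{equation}
\sum_{a,b,c}\av{\partial_c\alpha^{(h)}_{ab}\,\partial_b\alpha^{(h)}_{ac}}=\sum_{a,b,c}\av{\alpha^{(h)}_{ab}\,\partial_c^*\partial_b\alpha^{(h)}_{ac}}=-2\|\alpha^{(h)}\|_2^2 .
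\end{equation}
By Mehler's formula the sum in~\eqref{Gamma} has the average $-2F(S)$, so $\av{\Gamma(p,q)}=2F(S)\Delta$. Finally, $|\Delta|\le1$, $\Delta(p,p)=1$ and $S=1-\mathrm{dist}^2/2+o(\mathrm{dist}^2)$. Laplace's method gives the limit of $h\gamma_h$.
\end{proof}

\subsection{Reduction to Local Forms}
\label{secC}

For an antisymmetric array $\psi$, so that $\psi_{jj}=0$, we introduce the energy
\begin{equation}
\cE(\psi)=\sum_j\cE_j,\qquad \cE_j=\sum_{k\ne l}\frac{(\psi_{kj}-\psi_{lj})^2}{\ell_{kl}^2}.
\end{equation}

\begin{lemma}\label{dirichlet}
For $\beta=\sum_{i<j}\psi_{ij}(\lambda)\Omega_{ij}$ we have $|\nabla\beta|^2=\sum_{i<j}|\nabla_\lambda\psi_{ij}|^2+\varrho^2\cE(\psi)$ at non-degenerate matrices. Moreover,
\begin{equation}\label{hardy}
4\sum_{i<j}\frac{\psi_{ij}^2}{\ell_{ij}^2}\le\cE(\psi),
\end{equation}
and for $|i|,|j|\le\kappa N$ there are functions $Y_{ij}$ of the levels, not depending on $\psi$, with
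\begin{equation}\label{chain}
|\psi_{ij}|\le Y_{ij}\min(\cE_i,\cE_j)^{1/2},\qquad \|Y_{ij}\|_r\le C_r\ln(1+|i-j|).
\end{equation}
\end{lemma}

\begin{proof}
We work at a diagonal matrix. The diagonal directions give the first term. Each of the two unit directions in $V_{kl}$ is tangent to the unitary orbit. It rotates the eigenvectors $k$ and $l$ into each other with angular velocity $1/(\sqrt2|\lambda_k-\lambda_l|)$. At unit angular velocity and for $j\neq k,l$, the derivative of $\psi_{kj}\Omega_{kj}+\psi_{lj}\Omega_{lj}$ is, up to phases of the eigenvectors,
\begin{equation}
(\psi_{kj}-\psi_{lj})\,\ii\,(dH_{kj}\wedge dH_{jl}+dH_{lj}\wedge dH_{jk}).
\end{equation}
Its squared length is $2(\psi_{kj}-\psi_{lj})^2$. The traceless $2\times2$ block $(k,l)$ rotates twice as fast, so $\psi_{kl}\Omega_{kl}$ contributes $4\psi_{kl}^2$. These derivatives are mutually orthogonal, and summation gives $\varrho^2\cE(\psi)$.

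The terms $j\in\{k,l\}$ of $\cE$ give~\eqref{hardy}. For~\eqref{chain}, let $I\subset I'=[k,l]$ be intervals of labels with $|I'|\le2|I|$. By the Cauchy--Schwarz inequality, the means of $\psi_{\cdot j}$ over $I$ and $I'$ differ by at most $\sqrt2\,\cE_j^{1/2}\ell_{kl}/|I'|$. We pass from $\{i\}$ to the interval between $i$ and $j$, and from there to $\{j\}$, in $O(\ln(1+|i-j|))$ such steps. Now use $\psi_{jj}=0$, Lemma~\ref{spacings} and antisymmetry.
\end{proof}

Together with~\eqref{star}, the lemma gives the following principle:
\begin{equation}\label{dual}
\Bigl|\sum_{i<j}\phi_{ij}\psi_{ij}\Bigr|\le Y\cE(\psi)^{1/2}\ \text{ for all }\psi\qquad\Longrightarrow\qquad\Bigl\|\varrho^2\sum_{i<j}\phi_{ij}\Omega_{ij}\Bigr\|_*\le\varrho\|Y\|_2 .
\end{equation}

Fix a finitely supported real sequence $(a_k)$ and put $A_{ij}=\sum_{i\le k<j}a_k=-A_{ji}$ for $i\le j$. We have to study
\begin{equation}
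\omega=\sum_ka_k\omega_k=\varrho^2\sum_{i<j}\frac{A_{ij}}{\ell_{ij}^2}\,\Omega_{ij},\qquad W[\omega]=2\pi\sum_ka_kG_k .
\end{equation}
For a fixed window size $L$ we define the reduced resolvents and the local variables
\begin{equation}
R_i=\sum_{j\ne i}\frac{P_j}{\ell_i-\ell_j},\qquad \bg=\Bigl(g_{-L},\dots,g_{L-1},\sum_{|i|\le L}\tr R_i^2\Bigr)\in\mathbb{R}^{2L+1}.
\end{equation}
By Lemma~\ref{spacings}, $\bg$ is tight. Where $\bg$ is bounded, each level in the window is separated from all other levels. For $\chi\in C_c^\infty(\mathbb{R}^{2L+1})$ with $0\le\chi\le1$, the \emph{local form}
\begin{equation}\label{local}
\alpha=\varrho^2\chi(\bg)\sum_{-L\le i<j\le L}\frac{A_{ij}}{\ell_{ij}^2}\,\Omega_{ij}
\end{equation}
is therefore smooth on all of $V$, with bounded derivatives. We write $\chi\to1$ if $\chi=1$ on balls whose radii tend to infinity.

\begin{lemma}\label{approx}
We have
\begin{equation}
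\|\omega-\alpha\|_*\le\delta\varrho,\qquad \|W[\omega]-W[\alpha]\|_2^2\le\delta^2\varrho^2\sup_hh|\gamma_h|,
\end{equation}
where $\delta$ does not depend on $M$ or $S$, and $\limsup_{N\to\infty}\delta$ tends to zero when first $\chi\to1$ and then $L\to\infty$.
\end{lemma}

\begin{proof}
We split $\omega-\alpha$ according to $m=\max(|i|,|j|)$. The coefficients $A_{ij}$ are bounded. For large $L$, the conditions $A_{ij}\ne0$ and $m>L$ imply $|i-j|\ge m/2$.

For $m\le L$, Eq.~\eqref{hardy} allows us to use~\eqref{dual} with $Y^2=(1-\chi)^2\sum A_{ij}^2\ell_{ij}^{-2}$. By Lemma~\ref{spacings} this finite sum is bounded in $L^{5/4}$. Hence $\|Y\|_2\to0$ as $\chi\to1$, uniformly in $N$.

For $L<m\le\kappa N$ we apply~\eqref{chain} with the index of larger modulus. This gives~\eqref{dual} with
\begin{equation}\label{middle}
Y^2=\sum_{L<|j|\le\kappa N}\Bigl(\sum_{i\ne j,\,|i|\le|j|}\frac{|A_{ij}|Y_{ij}}{\ell_{ij}^2}\Bigr)^2,\qquad \av{Y^2}\le C\sum_{j>L}\frac{\ln^2j}{j^2}.
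\end{equation}

For $m>\kappa N$ we use $\|\cdot\|_*\le\|\cdot\|_2$. There are at most $N^2$ orthogonal terms, each with $\av{\ell_{ij}^{-4}}\le CN^{-4}$. This part has norm $O(1)=o(\varrho)$.

These three bounds persist if $\omega-\alpha$ is multiplied by a function $\chi'$ of the eigenvalues with $0\le\chi'\le1$. Choose smooth functions $\chi'$ with compact support in the set of non-degenerate matrices, equal to one on compact sets that exhaust it. Lemma~\ref{exact} applies to $\chi'(\omega-\alpha)$. Almost surely, $\chi'=1$ on $H(M)$ eventually, and Fatou's lemma gives the second bound.
\end{proof}

\subsection{Moments of Local Forms}
\label{secD}

In this subsection $L$ and $\chi$ are fixed. A \emph{trace monomial} at $H$ in directions $B_1,\dots,B_k\in V$ is a product of the following factors:
\begin{itemize}
\item a function $\phi(\bg)$ with $\phi\in C_c^\infty(\mathbb{R}^{2L+1})$;
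\item scalars $\tr R_i^m$ with $m\ge2$ and $|i|\le L$;
\item alternating traces $\tr(Z_1B_{j_1}Z_2B_{j_2}\cdots)$, where each letter $Z$ is $P_i$ or a positive power of $R_i$ with $|i|\le L$.
\end{itemize}
Each direction must occur exactly once. The form~\eqref{local} is $\varrho^2$ times a finite linear combination of trace monomials. First order perturbation theory gives $\nabla_B\lambda_i=\tr P_iB$ and
\begin{equation}
\nabla_BP_i=\varrho(R_iBP_i+P_iBR_i),\qquad
\nabla_BR_i=\varrho\bigl(R_iBR_i-R_i^2\tr P_iB-R_i^2BP_i-P_iBR_i^2\bigr).
\end{equation}
Thus the $k$th derivative of $\alpha$ is $\varrho^{2+k}$ times an $N$-independent finite linear combination of trace monomials.

Consider trace monomials at several matrices $H(p_k)$. Pair all their directions so that partners belong to different monomials, and sum each pair over an orthonormal basis of $V$. Then
\begin{equation}\label{contraction}
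|\text{contracted product}|\le C\prod_{\text{pairs }(k,l)}\tr D(p_k)D(p_l).
\end{equation}
Indeed, the identity $\sum_BB_{ij}B_{i'j'}=\delta_{ij'}\delta_{ji'}$ turns the alternating traces into traces of words in the letters. Each pair $(k,l)$ creates two adjacencies between a letter at $p_k$ and a letter at $p_l$, and there are no other adjacencies. In particular, each word has at least two letters. On the support of $\phi$ the scalars are bounded and $Z=D^{1/2}\tilde ZD^{1/2}$ with $\|\tilde Z\|\le C$. Each adjacency therefore costs the Hilbert--Schmidt norm of $D(p_k)^{1/2}D(p_l)^{1/2}$, which proves~\eqref{contraction}.

A \emph{pair observable} $\Phi(H,H')$ is such a contraction of one monomial at $H$ with one at $H'$. It is bounded in every $L^r$ by Lemma~\ref{overlap}. The next lemma is proved in Appendix~\ref{appA}.

\begin{lemma}\label{pairlemma}
(a) If $s>0$ and $x\to x_0\in(0,\infty)$ in~\eqref{pair}, then $\av{\Phi(H,H')}$ has a limit that depends only on $\Phi$ and $x_0$.

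(b) Let $p\ne\tilde p$ be fixed, and let $\varrho\,\mathrm{dist}(p,q)$ and $\varrho\,\mathrm{dist}(\tilde p,\tilde q)$ be fixed and positive. Then the covariance of $\Phi(H(p),H(q))$ and $\tilde\Phi(H(\tilde p),H(\tilde q))$ tends to zero.
\end{lemma}

\subsubsection{The Second Moment}

By~\eqref{contraction} and Lemma~\ref{overlap}, $F(s)\le C\varrho^4(1+x)^{-4+\varepsilon}$ for $s\ge1/2$. For $0\le s\le1/2$ we have $F(s)\le F(1/2)\le C\varrho^\varepsilon$. We substitute $s\,ds=-x\,dx/\varrho^2$ in~\eqref{star}. Lemma~\ref{pairlemma}(a) and dominated convergence show that
\begin{equation}\label{Valpha}
\cV_\alpha=\lim_{N\to\infty}\frac{2\|\alpha\|_*^2}{\varrho^2}=2\int_0^\infty\Bigl(\lim_{N\to\infty}\varrho^{-4}\av{\alpha(H)\cdot\alpha(H')}\Bigr)x\,dx
\end{equation}
exists and depends only on $(a_k)$, $L$ and $\chi$. Each fixed Hermite degree is negligible, since $\|\alpha^{(h)}\|_2^2\le2^{h-1}F(1/2)=o(\varrho^2)$. Eq.~\eqref{variance} now yields
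\begin{equation}\label{second}
\varrho^{-2}\av{W[\alpha]^2}\to2\pi\cA\,\cV_\alpha .
\end{equation}

\subsubsection{Higher Moments}

Consider a diagram on $m\ge2$ points, and put $x_{kl}=\varrho\sqrt{1-S(p_k,p_l)^2}$. A leg that differentiates carries a factor $\varrho$ and a weight of at most $x_{kl}/\varrho$. By~\eqref{contraction} and Lemma~\ref{overlap} it costs $(1+x_{kl})^{-1+\varepsilon}$ in total. Two paired legs together cost $(1+x_{kl})^{-2+\varepsilon}$. H\"older's inequality gives
\begin{equation}\label{legs}
\|\text{diagram}\|_r\le C\varrho^{2m}\prod_{\text{legs }k\to l}(1+x_{kl})^{-1+\varepsilon}\le C\varrho^{2m}\prod_{k=1}^m(1+x_{k\pi(k)})^{-2+2\varepsilon},
\end{equation}
where $\pi(k)$ is an index $l\neq k$ that minimizes $x_{kl}$. We partition $M^m$ according to the map $\pi$.

Suppose that $\pi$ is not an involution. Then its graph has at most $(m-1)/2$ components. In each component we keep a spanning tree and integrate over its leaves successively, using $\varrho^2\int(1+x_{kl})^{-2+2\varepsilon}dp_k\le C\varrho^{2\varepsilon}$. Each root gives $O(\varrho^2)$. The total is $O(\varrho^{m-1+2m\varepsilon})=o(\varrho^m)$.

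Suppose that $\pi$ is an involution. We describe each of its pairs by the point $p_k$ and the rescaled displacement $y_k=\varrho\exp_{p_k}^{-1}p_{\pi(k)}$. Including the Jacobian, the bound~\eqref{legs} becomes $C\varrho^m\prod(1+|y_k|)^{-4+4\varepsilon}$, which is integrable. If the diagram has a leg $k\to l\ne\pi(k)$, we gain the factor
\begin{equation}
\Bigl(\frac{1+x_{k\pi(k)}}{1+x_{kl}}\Bigr)^{1-\varepsilon}\le1 .
\end{equation}
It tends to zero for fixed displacements and distinct base points. By dominated convergence the contribution is $o(\varrho^m)$.

Hence only those diagrams matter whose connected components all have two points. Put $\Gamma=\iint\Gamma(p,q)\,dp\,dq$, see~\eqref{Gamma}. We have shown
\begin{equation}\label{moments}
\av{W[\alpha]^m}=\begin{cases}(m-1)!!\,\av{\Gamma^{m/2}}+o(\varrho^m),&m\text{ even},\\ o(\varrho^m),&m\text{ odd}.\end{cases}
\end{equation}
By~\eqref{legs}, $\|\Gamma(p,q)\|_r\le C\varrho^4(1+x)^{-4+4\varepsilon}$, so $\Gamma/\varrho^2$ is bounded in every $L^r$. Since $|S\Delta_0-\Delta|\le4x^2/\varrho^2$, the quantity $\varrho^{-4}\Gamma(p,q)$ at fixed displacement is a combination of pair observables with bounded coefficients. Lemma~\ref{pairlemma}(b) and dominated convergence show that the variance of $\Gamma/\varrho^2$ tends to zero. Its mean is given by~\eqref{second}. Thus $\Gamma/\varrho^2\to2\pi\cA\cV_\alpha$ in every $L^r$. By~\eqref{moments}, $W[\alpha]/\varrho$ converges in law to a centered Gaussian of variance $2\pi\cA\cV_\alpha$.

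\subsection{The Limit Laws}
\label{secE}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By Lemma~\ref{approx} and~\eqref{Valpha}, the limit
\begin{equation}\label{Vdef}
\cV(a)=\lim_{N\to\infty}\frac{2\|\omega\|_*^2}{\varrho^2}
\end{equation}
exists and is approximated by the numbers $\cV_\alpha$. It therefore does not depend on $E$ or $n(N)$, and its definition involves neither $M$ nor $S$. It is a non-negative quadratic form in $(a_k)$. Replacing $n$ by $n+1$ shows that it is shift invariant, so that $\cV(a)=\sum_{k,l}a_ka_lc_{k-l}$ defines a stationary covariance.

We have $\sup_hh|\gamma_h|<\infty$. By Lemma~\ref{approx} and Sec.~\ref{secD}, $W[\omega]/\varrho$ converges, together with its second moment, to a centered Gaussian of variance $2\pi\cA\cV(a)$. As $W[\omega]=2\pi\sum_ka_kG_k$, the Cram\'er--Wold theorem and polarization give the asserted convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
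We split off the spherical average of the field and write $H(p)=sH_0+\sqrt{1-s^2}X(p)$. By isotropy, $H_0$ is a GUE matrix independent of the unit variance field $X$. Taylor expansion of $f$ shows that $x^2\to t/4\pi$ and that the covariance of $X$ converges to $p\cdot q$ with all derivatives. It also gives $0<S\le e^{-c\epsilon_N^2|p-q|^2}$, whence $h|\gamma_h|\le C\cA=O(\varrho^{-2})$ for all $h$. By Lemma~\ref{approx} it suffices to show that each $W[\alpha]$ has a limit law which, for given $(a_k)$, $L$ and $\chi$, depends only on $t$. We have
\begin{equation}
W[\alpha]=x^2\int_M\chi(\bg)\sum_{-L\le i<j\le L}\frac{A_{ij}}{\ell_{ij}^2}\;\ii\tr(P_i\,dX\wedge P_j\,dX),
\end{equation}
where the spectral data are those of $H(p)$.

First restrict the sums $\tr R_i^2$ in $\bg$ to a large fixed window. Then replace the levels and projections by those of the $(2K+1)$-dimensional compression in Lemma~\ref{locality} of Appendix~\ref{appA}, applied to the pair $(H_0,H(p))$. The differential $dX(p)$ is independent of $(H_0,X(p))$, and the coefficients are bounded. Both replacements therefore cause an arbitrarily small error in $L^2$, uniformly in $p$. The resulting integral is a continuous function of $x$, $s$, finitely many unfolded levels of $H_0$, and the compression of $X$ regarded as a $C^1$ field. The last two are independent, and all of them converge in law to limits that depend only on $t$.
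\end{proof}

\subsection{Correlations Between Distant Gaps}
\label{secF}

Here the constants do not depend on $(a_k)$. We write $|a|^2=\sum_ka_k^2$ and $\widehat a(\theta)=\sum_ka_ke^{-\ii k\theta}$.

By Lemma~\ref{spacings}, applied with $n+i$ in place of $n$, the distance $\ell_{i,i+m}$ converges in law to the $m$th positive point $\zeta_m$ of the sine process under its Palm measure. Apart from the point at the origin, this process is determinantal with a Hermitian kernel and density $1-\sin^2(\pi t)/(\pi t)^2$, see Ref.~\onlinecite{ST}. The number of its points in $(0,t]$ thus has mean $t+O(1)$ and variance at most $t$. By Chebyshev's inequality, $|\zeta_m-m|\le m^{2/3}$ except with probability $O(m^{-1/3})$. Together with the moment bounds of Lemma~\ref{spacings}, this gives constants $\eta\in(0,1)$ and $m_0$ such that
\begin{equation}\label{rigid}
\|m^2\zeta_m^{-2}-1\|_4+\|m^{-2}\zeta_m^2-1\|_1\le Cm^{-\eta}\qquad(m\ge m_0).
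\end{equation}

We replace the random conductances $\ell_{kl}^{-2}$ by their limiting averages $u_m=\av{\zeta_{|m|}^{-2}}$, with $u_0=0$. For antisymmetric arrays on $\mathbb{Z}^2$ let
\begin{equation}
\bar\cE(\psi)=\sum_{j,k,l}u_{k-l}(\psi_{kj}-\psi_{lj})^2,\qquad \Lambda(\psi)=\sum_{i<j}A_{ij}u_{j-i}\psi_{ij}.
\end{equation}
Let $\cH$ be the Hilbert space of such arrays with $\bar\cE(\psi)<\infty$, and let $\Lambda_L$ be the part of $\Lambda$ with $|i|,|j|\le L$. This deterministic problem is solved in Appendix~\ref{appB}.

\begin{lemma}\label{lattice}
Finitely supported arrays are dense in $\cH$. The functional $\Lambda$ is bounded on $\cH$, and $\Lambda_L\to\Lambda$ in norm. The vector $\bar\psi\in\cH$ that represents $\Lambda$ satisfies
\begin{equation}\label{latticeeq}
\bar\cV(a):=2\bar\cE(\bar\psi)=\int_{-\pi}^\pi|\widehat a(\theta)|^2\,\bar c(\theta)\frac{d\theta}{2\pi},\qquad \sum_{k,j}(\bar\psi_{k+m,j}-\bar\psi_{kj})^2\le C|m||a|^2,
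\end{equation}
where $\bar c(\theta)>0$ and $\bar c(\theta)=\frac14\ln(2\pi/|\theta|)+O(1)$ for $\theta\ne0$.
\end{lemma}

\subsubsection{The Lower Bound}

For a deterministic, finitely supported $\psi$ take $\beta=\sum_{i<j}\psi_{ij}\Omega_{ij}$. This form is bounded, and it is smooth outside a set of codimension three. By Lemmas~\ref{dirichlet} and~\ref{spacings}, $\varrho^{-2}\av{|\nabla\beta|^2}\to\bar\cE(\psi)$. Hence $\beta$ lies in the Gaussian Sobolev space, and $|\av{\alpha\cdot\beta}|\le\|\alpha\|_*\|\nabla\beta\|_2$ for the local forms $\alpha$. In the limit of Lemma~\ref{approx} this becomes $2\Lambda(\psi)^2\le\cV(a)\bar\cE(\psi)$. By density,
\begin{equation}\label{lower}
\cV(a)\ge\bar\cV(a).
\end{equation}

\subsubsection{The Upper Bound}

By the proof of Lemma~\ref{approx}, it suffices to apply~\eqref{dual} to the functional
\begin{equation}\label{split}
\sum_{-L\le i<j\le L}\frac{A_{ij}\psi_{ij}}{\ell_{ij}^2}=\Lambda_L(\psi)+\sum_{-L\le i<j\le L}A_{ij}\bigl(\ell_{ij}^{-2}-u_{j-i}\bigr)\psi_{ij},
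\end{equation}
and then to let $N\to\infty$ and $L\to\infty$.

In the last sum consider the terms with $j-i=m$, and note that $\sum_iA_{i,i+m}^2\le m^2|a|^2$. For $m<m_0$, Eq.~\eqref{hardy} gives a multiplier $Y$ with $\|Y\|_2\le C|a|$. For $m\ge m_0$, Eq.~\eqref{chain} gives
\begin{equation}
Y^2=\sum_iA_{i,i+m}^2\bigl(\ell_{i,i+m}^{-2}-u_m\bigr)^2Y_{i,i+m}^2,\qquad\limsup_{N\to\infty}\|Y\|_2\le C|a|\,m^{-1-\eta}\ln(1+m)
\end{equation}
by~\eqref{rigid}. The sum of these bounds over $m$ is at most $C|a|$.

For $\Lambda_L$ we use Thomson's principle. Consider families $I=(I_{klj})_{k\ne l}$ with the scalar product $(I,I')=\sum u_{k-l}I_{klj}I'_{klj}$, and let $(\partial\psi)_{klj}=\psi_{kj}-\psi_{lj}$. A finitely supported $I$ \emph{represents} the functional $\psi\mapsto(I,\partial\psi)$ on all antisymmetric arrays. Since $\psi_{ij}=(\partial\psi)_{ijj}$, the functional $\Lambda_L$ has such a representation.

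A family orthogonal to all representations of zero obeys $I_{klj}=I_{kjj}-I_{ljj}$ and $I_{ijj}=-I_{jii}$, where $I_{jjj}=0$. Thus the orthogonal complement of these representations is exactly $\partial\cH$. It follows that representations $I$ of $\Lambda_L$ come arbitrarily close to their common projection onto $\partial\cH$. This projection tends to $\partial\bar\psi$ as $L\to\infty$. For each such $I$ and large $N$, the Cauchy--Schwarz inequality gives
\begin{equation}
\Lambda_L(\psi)^2\le Y^2\cE(\psi),\qquad Y^2=\sum u_{k-l}^2\ell_{kl}^2I_{klj}^2,\qquad \lim_{N\to\infty}\av{Y^2}\le\sum u_{k-l}\bigl(1+C|k-l|^{-\eta}\bigr)I_{klj}^2 .
\end{equation}
By~\eqref{latticeeq}, the limit of the last sum as $I\to\partial\bar\psi$ is at most $\bar\cE(\bar\psi)+C|a|^2\sum_{m\geq1}m^{-1-\eta}$.

Adding both parts of~\eqref{split}, we find $\cV(a)^{1/2}\le(\bar\cV(a)+C|a|^2)^{1/2}+C|a|$. With~\eqref{lower}, this gives for all $t\in(0,1]$
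\begin{equation}\label{sandwich}
\bar\cV(a)\le\cV(a)\le(1+t)\bar\cV(a)+C|a|^2/t .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The form $\cV(a)$ is the integral of $|\widehat a|^2$ against the even spectral measure of $(c_k)$. By the Fej\'er--Riesz theorem, every non-negative even trigonometric polynomial equals $|\widehat a|^2$ for some real $(a_k)$. Therefore~\eqref{sandwich} holds for the measures themselves. The spectral measure thus has a density with $\bar c\le\widehat c\le(1+t)\bar c+C/t$ almost everywhere, simultaneously for all rational $t$. Choosing $t$ of order $(\ln(2\pi/|\theta|))^{-1/2}$ proves~\eqref{spectral}. Integration against $\sin^2(m\theta/2)/\sin^2(\theta/2)$ gives~\eqref{mlogm}.
\end{proof}

\section{Conclusions}
\label{secV}

We proved that the Chern numbers of Gaussian unitary matrix fields have universal statistics. For this invariant, the question about the admissible parametric dependences has a simple answer: every smooth Gaussian field satisfying~\eqref{nondeg} is admissible, and only its area matters. The correlations between gaps seen in simulations persist in the limit. They stem from the long-range conductances $\ell_{kl}^{-2}$ that govern the mixing of eigenvectors.

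Several problems remain. We characterized the constants $c_k$ by~\eqref{Vdef} but did not evaluate them in closed form. The law $c_k\sim1/(8|k|)$ is established only in the averaged sense of Theorem~\ref{thm2}. Our proofs use Gaussian integration by parts and unitary invariance, so non-Gaussian entries are not covered. It would also be natural to treat the second Chern number of symplectic fields on four-manifolds in the same way.

\appendix

\section{Locality and decorrelation}
\label{appA}

Let $s>0$ and $x\to x_0\in(0,\infty)$ in~\eqref{pair}. We give the eigenvectors of $H$ independent uniform phases and work in this basis. Then
\begin{equation}
B=\varrho(H'/s-\lambda_0)=\mathrm{diag}(\ell_j)+yX,\qquad y=x/s\to x_0,
\end{equation}
where $X$ is a GUE matrix independent of the levels. Let $B^K$ and $X^K$ be the compressions to the labels $|j|\le K$. We index the eigenvalues $b_j^K$ and eigenprojections $P_j^K$ of $B^K$ increasingly by the same labels.

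\begin{lemma}\label{locality}
For fixed $j$, the quantity $|\ell_j'-(b_j^K-b_0^K)|+\|P_j'-P_j^K\|$ tends to zero in probability when first $N\to\infty$ and then $K\to\infty$.
\end{lemma}

\begin{proof}
We treat all labels $|j|\le L$ at once. For large $K\le N$ write
\begin{equation}
B^{2K}=\begin{bmatrix}B^K&Q\\Q^\dagger&O\end{bmatrix},\qquad\Sigma(z)=Q(O-z)^{-1}Q^\dagger,\qquad\tau=y^2\tr O^{-1}.
\end{equation}
By Lemma~\ref{spacings} and the standard norm bound for the GUE, outside an event of probability $O(1/K)$ we have $\|X^{2K}\|\le C\sqrt K$ and
\begin{equation}
|\ell_j|\le\sqrt K\ \ (|j|\le L+1),\qquad|\ell_j|\ge K^{0.6}\ \ (|j|>K^{2/3}),\qquad|\ell_j|\ge K^{0.98}\ \ (|j|>K).
\end{equation}
By Weyl's inequality, the eigenvalues of $B^K$, $B^{2K}$ and $O$ lie within $C\sqrt K$ of the corresponding $\ell_j$. We therefore only need real $z=O(\sqrt K)$. For these, $O-z$ has as many negative eigenvalues as negative labels, and
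\begin{equation}
\|(O-z)^{-1}\|\le CK^{-0.98},\qquad\|\Sigma(z)\|+|\tau|\le CK^{0.02},\qquad\|\Sigma(z)-\Sigma(0)\|\le CK^{-0.46}.
\end{equation}

The block $Q$ is Gaussian and independent of $B^K$ and $O$. Given these two matrices and a unit vector $w$, Bernstein's inequality bounds the probability of $|w^\dagger\Sigma(0)w-\tau|>K^{-1/8}$ by $2\exp(-cK^{0.71})$. We apply this to a $1/4$-net of the unit sphere in the range of $\sum_{|j|\le K^{2/3}}P_j^K$, which has at most $\exp(CK^{2/3})$ points. On the orthogonal complement, $T=B^K-\tau-z$ satisfies $|T|\ge K^{0.6}/2$. Hence, outside an event of probability $O(1/K)$ and for all the above $z$,
\begin{equation}\label{formbound}
\bigl\|(1+|T|)^{-1/2}(\Sigma(z)-\tau)(1+|T|)^{-1/2}\bigr\|\le\delta:=CK^{-1/8}.
\end{equation}

The Schur complement $B^K-z-\Sigma(z)$ thus lies between $T-\delta(1+|T|)$ and $T+\delta(1+|T|)$. The number of eigenvalues of $B^{2K}$ below $z$ is the number of negative eigenvalues of this complement plus that of $O-z$. Taking $z=b_j^K-\tau\pm2\delta$ gives
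\begin{equation}\label{step}
|b_j^{2K}-b_j^K+\tau|\le2\delta\qquad(|j|\le L+1).
\end{equation}

Next let $(w,w')$ be a unit eigenvector of $B^{2K}$ for $z=b_j^{2K}$ with $|j|\le L$. Then $|w'|\le CK^{-0.48}$ and $Tw=(\Sigma(z)-\tau)w$. By~\eqref{formbound}, $\tilde w=(1+|T|)^{1/2}w$ satisfies $|T(1+|T|)^{-1}\tilde w|\le\delta|\tilde w|$. Suppose that the two spacings of $B^K$ next to $b_j^K$ exceed a fixed $\gamma\in(0,1)$. For large $K$ it follows that $|(1-P_j^K)\tilde w|\le C\delta|\tilde w|/\gamma$. Since $|P_j^K\tilde w|\le2$, we obtain $\|P_j^{2K}-P_j^K\|\le C\delta/\gamma$.

We now sum over $K,2K,4K,\dots$ until the compression equals $B$. The shifts $\tau$ cancel in differences of eigenvalues. By~\eqref{step}, the central spacings at all stages are within $CK^{-1/8}$ of $g_j'/s$. The latter exceed $2\gamma$ with probability close to one if $\gamma$ is small. The errors in the projections are then summable as well.
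\end{proof}

\begin{proof}[Proof of Lemma~\ref{pairlemma}]
(a) Restricting $R_i$ or $R_i'$ to labels $|j|\le L'$ changes it by $O(L'^{-1/2})$ in the Hilbert--Schmidt norm, in every $L^r$. Each trace in $\Phi$ contains at least two such factors or projections, so $\Phi$ changes by $O(L'^{-1/2})$ in $L^2$. The truncated observable is a bounded Lipschitz function of finitely many levels and projections. By Lemma~\ref{locality}, it is approximated in $L^2$ by a bounded, almost everywhere continuous function of $y$, $(\ell_j)_{|j|\le K}$ and $X^K$. These variables converge in law by Lemma~\ref{spacings}, with a limit that depends only on $x_0$.

(b) Write both pairs in the form~\eqref{pair}, with matrices $(H,X)$ and $(\tilde H,\tilde X)$. These four matrices are jointly Gaussian, and $H$ and $\tilde H$ have the fixed correlation $s_0=S(p,\tilde p)\in(-1,1)$. By the approximation in (a), we must show that $(\bg,X^K)$ and $(\tilde\bg,\tilde X^K)$ become independent, where $\bg$ now has the window size $K$. The variables are tight and $X^K,\tilde X^K$ are Gaussian. It therefore suffices to factorize
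\begin{equation}\label{factor}
\av{\phi(\bg)\,\tilde\phi(\tilde\bg)\,m(X^K)\,\tilde m(\tilde X^K)}
\end{equation}
for $\phi,\tilde\phi\in C_c^\infty$ and monomials $m,\tilde m$ in the entries.

The average over the phases annihilates a monomial unless it is a product of traces $\tr(P_{i_1}X\cdots P_{i_k}X)$. We integrate all factors $X$ and $\tilde X$ by parts. Pairing two factors $X$ produces Kronecker symbols and a shorter monomial of the same kind, and likewise for $\tilde X$. Since $X$ is independent of $H$ and $\tilde X$ of $\tilde H$, every other contraction joins the two groups. By~\eqref{contraction} and Lemma~\ref{overlap}, each of these costs at most $C\varrho\tr D\tilde D$, which is $O(\varrho^{-1+\varepsilon})$ in every $L^r$. Thus~\eqref{factor} equals $\av{\phi\tilde\phi}\av{m}\av{\tilde m}+o(1)$.

By Mehler's formula, the covariance of $\phi(\bg)$ and $\tilde\phi(\tilde\bg)$ is at most $\sum_{h\ge1}|s_0|^h\|\phi^{(h)}\|_2\|\tilde\phi^{(h)}\|_2$ in modulus. It remains to show that $\|\phi^{(h)}\|_2\to0$ for fixed $h\ge1$. By unitary invariance, $\phi^{(h)}$ is a polynomial of degree at most $h$ in the centered traces $t_k$ of $(H/\sqrt N)^k$, $k\le h$. These converge with all moments to a non-degenerate Gaussian vector~\cite{Johansson}. As $\|\phi^{(h)}\|_2$ is bounded, so are the coefficients of the polynomial. Direct differentiation gives
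\begin{equation}
|\nabla\ell_{ij}\cdot\nabla t_k|\le\frac CN\,\ell_{ij}\bigl(1+\|H\|/\sqrt N\bigr)^k .
\end{equation}
The same bound then holds with $\ell_{ij}$ replaced on both sides by any component of $\bg$. Therefore $h\|\phi^{(h)}\|_2^2=\av{\nabla\phi(\bg)\cdot\nabla\phi^{(h)}}=O(1/N)$.
\end{proof}

\section{Evaluating the lattice problem}
\label{appB}

We prove Lemma~\ref{lattice}. The symbol of the network is $e(\xi)=\sum_mu_m|e^{\ii m\xi}-1|^2$. For $u_m=m^{-2}$ it would equal $2\pi|\xi|-\xi^2$ on $[-\pi,\pi]$. By~\eqref{rigid} we have $u_m=m^{-2}+O(|m|^{-2-\eta})$ and $u_m\ge cm^{-2}$ for $m\neq0$. Hence $e$ is even, periodic and Lipschitz, and on $[-\pi,\pi]$
\begin{equation}\label{symbol}
e(\xi)\ge c|\xi|,\qquad e'(\xi)=2\pi\,\mathrm{sgn}\,\xi+O(|\xi|^\eta).
\end{equation}

For $\psi\in\cH$ the first differences in both indices are square summable. As the two difference operators commute, their Fourier transforms are $(e^{\ii\xi}-1)\widehat\psi$ and $(e^{\ii\xi'}-1)\widehat\psi$ for a single antisymmetric function $\widehat\psi(\xi,\xi')$. Parseval's identity gives
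\begin{equation}
\bar\cE(\psi)=\frac12\iint\bigl(e(\xi)+e(\xi')\bigr)|\widehat\psi|^2\,\frac{d\xi\,d\xi'}{4\pi^2}.
\end{equation}
Trigonometric polynomials are dense in this weighted $L^2$ space, so finitely supported arrays are dense in $\cH$. Inequality~\eqref{chain} holds for $\bar\cE$ with $Y_{ij}=C\ln(1+|i-j|)$. The estimate~\eqref{middle} then shows that $\Lambda$ is bounded and that $\Lambda_L\to\Lambda$.

We have $\Lambda(\psi)=\frac12\sum_{i,j}\phi_{ij}\psi_{ij}$ with the square summable array $\phi_{ij}=A_{ij}u_{j-i}$. Testing on finitely supported arrays shows that $\bar\psi$ has the Fourier transform $\widehat\phi/(e(\xi)+e(\xi'))$. From $\phi_{i+1,j+1}-\phi_{ij}=(a_j-a_i)u_{j-i}$ we obtain, with $\theta=\xi+\xi'$,
\begin{equation}
|\widehat\phi|=|\widehat a(\theta)|\,\frac{|e(\xi)-e(\xi')|}{4|\sin(\theta/2)|}\le C|\widehat a(\theta)| .
\end{equation}
The inequality in~\eqref{latticeeq} now follows from $\int|e^{\ii m\xi}-1|^2\xi^{-2}d\xi\le C|m|$. The identity in~\eqref{latticeeq} holds with
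\begin{equation}
\bar c(\theta)=\frac1{16\sin^2(\theta/2)}\int_{-\pi}^\pi\frac{\bigl(e(\xi)-e(\xi-\theta)\bigr)^2}{e(\xi)+e(\xi-\theta)}\,\frac{d\xi}{2\pi}.
\end{equation}
This function is positive, and it is bounded outside any neighborhood of $\theta=0$.

For small $\theta$, the numerator is $O(\theta^2)$ and the denominator is at least $c|\theta|$, so the region $|\xi|\le2|\theta|$ contributes $O(1)$. For $|\xi|>2|\theta|$, Eq.~\eqref{symbol} shows that the integrand, including the prefactor, equals
\begin{equation}
\frac{\pi}{4|\xi|}\Bigl(1+O\bigl(|\xi|^\eta+|\theta/\xi|\bigr)\Bigr).
\end{equation}
Integration against $d\xi/2\pi$ gives $\bar c(\theta)=\frac14\ln(1/|\theta|)+O(1)$, which completes the proof.

\end{document}
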